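\documentclass[12pt,a4paper]{amsart}
\usepackage{amssymb}
\newcommand{\di}{\,\mathrm{d}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Hn}{\mathbb{H}^n}
\newcommand{\cQ}{\mathcal{Q}}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}{Lemma}[section]
\newtheorem{Fact}{Fact}[section]

\title[Consecutive eigenvalues in hyperbolic space]{Bounds for all consecutive Dirichlet eigenvalues in hyperbolic space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the sharp Payne-P\'olya-Weinberger inequality for every pair of consecutive Dirichlet eigenvalues in $\mathbb H^2$ and $\mathbb H^3$: if a geodesic ball $S_k$ satisfies $\lambda_1(S_k)=\lambda_k(\Omega)$, then $\lambda_{k+1}(\Omega)\le\lambda_2(S_k)$. The same holds in $\Hn$ for every $n$, provided the radius of $S_k$ exceeds an absolute multiple of $\log n$.

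With no restriction on $n$, $k$ or the bounded set $\Omega$, we show that $\lambda_{k+1}-\lambda_k\le\frac4n\bigl(\lambda_k-\frac{(n-1)^2}4\bigr)$.
\end{abstract}
\maketitle

\section{Introduction}

Payne, P\'olya and Weinberger (PPW) conjectured that no ratio $\lambda_{k+1}/\lambda_k$ of Dirichlet eigenvalues of a Euclidean domain exceeds the value of $\lambda_2/\lambda_1$ for a ball \cite{PPW}. Ashbaugh and Benguria settled the case $k=1$ \cite{AB92}, and Benguria and Linde proved its hyperbolic counterpart \cite{BL}. Here we treat arbitrary $k$ in hyperbolic space.

Throughout, $\Hn$ has curvature $-1$ and $\Omega\subset\Hn$ is a nonempty bounded open set, with Dirichlet eigenvalues $\lambda_k(\Omega)$ counted with multiplicity. We denote by $S_k$ a geodesic ball with $\lambda_1(S_k)=\lambda_k(\Omega)$.

\begin{Theorem}[The PPW inequality for all eigenvalues]\label{ThmA}
Let $n=2$ or $n=3$. Then for every $k\ge1$
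\begin{equation}\label{EqMain}
\lambda_{k+1}(\Omega)\le\lambda_2(S_k).
\end{equation}
\end{Theorem}

A disjoint union of $k$ congruent balls gives equality. So (\ref{EqMain}) is optimal for each $k$ and each value of $\lambda_k$.

In $\R^n$ the cases $k=2,3$ follow from $k=1$ by a nodal domain argument \cite{AB93}. The case $k=4$ was proved recently by Song and Zhang \cite{SZ} and by Shi \cite{Shi}, and Huang, Song, Zhou and Zou obtained all $k$ in the Euclidean plane \cite{HSZZ}. Their inequality is the limit of (\ref{EqMain}) for small domains in $\mathbb H^2$. At the other end of the scale we can treat all dimensions:

\begin{Theorem}[Large comparison balls]\label{ThmB}
There is an absolute constant $C_0$ such that (\ref{EqMain}) holds for all $n\ge4$ and all $k\ge1$ whenever the radius of $S_k$ is at least $C_0\log n$.
\end{Theorem}

The classical universal bound in $\R^n$ is $\lambda_{k+1}-\lambda_k\le\frac4n\lambda_k$. In $\Hn$, Cheng and Yang \cite{CY} proved
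\begin{equation}\label{EqCY}
\sum_{i\le k}(\lambda_{k+1}-\lambda_i)^2\le4\sum_{i\le k}(\lambda_{k+1}-\lambda_i)\Bigl(\lambda_i-\frac{(n-1)^2}4\Bigr).
\end{equation}
Cheng conjectured that the factor $4$ can be lowered to $4/n$; see \cite{Luo} for results on special domains. We prove the gap bound that this conjecture predicts.

\begin{Theorem}[The universal gap bound in $\Hn$]\label{ThmC}
For all $n\ge2$ and $k\ge1$,
$$\lambda_{k+1}(\Omega)-\lambda_k(\Omega)\le\frac4n\Bigl(\lambda_k(\Omega)-\frac{(n-1)^2}4\Bigr).$$
\end{Theorem}

We do not prove (\ref{EqMain}) for $n\ge4$ and smaller radii, nor the summed inequality (\ref{EqCY}) with the factor $4/n$.

A test function for $\lambda_{k+1}$ must be orthogonal to $k$ eigenfunctions, while moving the origin provides only $n$ parameters. In the plane, \cite{HSZZ} overcomes this with complex test functions and a winding number. We use spinor-valued test functions and Bott periodicity. This produces a spin-orbit term in the energy, and most of our work goes into controlling it.

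Several ingredients are borrowed. The radial factor of the sharp test function is that of \cite{AB92,BL}. Lemma \ref{LemEnergy} extends Euclidean identities from \cite{LTZ,SZ,HSZZ}. The device of splitting off one real component and adding a multiple of the energy of the remainder comes from \cite{HSZZ}. The topological step is a nonlinear version of the fact that the Clifford spectrum of a tuple of Hermitian matrices is nonempty; compare \cite{Lor}.

Section \ref{SecPre} computes the energy of the test functions, and Section \ref{SecBalls} collects estimates for balls. Theorem \ref{ThmC} is proved in Section \ref{SecC}, and Theorems \ref{ThmA} and \ref{ThmB} in Section \ref{SecAB}. Three steps are deferred to the end: the `center of mass' theorem (Section \ref{SecCOM}), a quantitative monotonicity property of the radial factor (Section \ref{SecMono}), and the choice of one parameter (Section \ref{SecPhi}).

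\section{Preliminaries about spinor-valued functions in $\Hn$}\label{SecPre}

Let $(r,\chi)$, $\chi\in\mathbb S^{n-1}$, be geodesic polar coordinates about some point. We write
$$s=\sinh r,\qquad c=\cosh r,\qquad \sigma=\log\tanh\frac r2,\qquad \nu=\frac{n-2}2 .$$
A prime denotes $\mathrm d/\mathrm dr$ and a dot denotes $\mathrm d/\mathrm d\sigma=s\,\mathrm d/\mathrm dr$. Thus $\dot s=sc$ and $\dot c=s^2$. For $\lambda>(n-1)^2/4$ we put
$$a=\lambda-\frac{(n-1)^2}4,\qquad w=\Bigl(a+\frac14\Bigr)s^2 .$$
For a vector-valued $u\in H^1(\Hn)$, let $u_l(\sigma)$ be the component of $s^\nu u$ in the spherical harmonics of degree $l$, and set $\Lambda_l=l(l+n-2)$. Norms and inner products of these components are taken in $L^2(\mathbb S^{n-1})$, regarded as a real Hilbert space. The metric is $s^2(\mathrm d\sigma^2+\mathrm d\chi^2)$, and an integration by parts gives
\begin{gather*}
\cQ_\lambda[u]:=\int_{\Hn}\bigl(|\nabla u|^2-\lambda|u|^2\bigr)\di V=\sum_{l\ge0}Q_l[u_l],\\
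Q_l[F]=\int\Bigl(|\dot F|^2+\bigl((\nu+l)^2-w\bigr)|F|^2\Bigr)\di\sigma .
\end{gather*}
Smooth compactly supported functions vanishing near the pole are dense in $H^1(\Hn)$. All computations with quadratic forms are done for such functions and extended by continuity.

Let $n'$ be the odd one of the numbers $n,n+1$, and let $N=2^{(n'-1)/2}$. Fix Hermitian $N\times N$ matrices $\Gamma_1,\dots,\Gamma_{n'}$ with $\Gamma_i\Gamma_j+\Gamma_j\Gamma_i=2\delta_{ij}$, and write $\Gamma(x)=\sum x_j\Gamma_j$. The spin-orbit operator
$$L=-\sum_{i<j\le n}\Gamma_i\Gamma_j(\chi_i\partial_j-\chi_j\partial_i)$$
acts on $\C^N$-valued functions on $\mathbb S^{n-1}$. It is symmetric, preserves the degree $l$, and satisfies the standard identities \cite{DSS}
\begin{equation}\label{EqL}
L^2+2\nu L=-\Delta_{\mathbb S},\qquad -\Delta_{\mathbb S}\,\Gamma(\chi)=\Gamma(\chi)\,(-\Delta_{\mathbb S}+n-1+2L).
\end{equation}
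In particular $L\le l$ in degree $l$, and $L=0$ in degree $0$.

\begin{Lemma}\label{LemSpin}
Let $\xi\in\C^N$ be a unit vector. Let $f$ and $h$ be spherical harmonics of degree $l\ge1$, with $f$ real, $h$ $\C^N$-valued and $\operatorname{Re}\langle\xi,h\rangle=0$ pointwise. Then for $0<t\le l$
$$\bigl(f\xi+h,L(f\xi+h)\bigr)\le t|f|^2+\Bigl(\frac{\Lambda_l}t-2\nu\Bigr)|h|^2 .$$
\end{Lemma}
\begin{proof}
Since $\Lambda_l/t-2\nu\ge l$, we may assume $f\ne0$. Put $e_0=f\xi/|f|$. The matrices $\Gamma_i\Gamma_j$ are skew-Hermitian, so $(e_0,Le_0)=0$. By (\ref{EqL}), $e_1=\Lambda_l^{-1/2}Le_0$ is a unit vector and $Le_1=\Lambda_l^{1/2}e_0-2\nu e_1$. Write $h=\alpha e_1+\tilde h$ with $\tilde h\perp e_0,e_1$. The left hand side is at most $2\Lambda_l^{1/2}|f|\alpha-2\nu\alpha^2+l|\tilde h|^2$, and $2\Lambda_l^{1/2}|f|\alpha\le t|f|^2+\Lambda_l\alpha^2/t$.
\end{proof}

By a \emph{profile} we mean a piecewise smooth, nondecreasing function $g\in C^1[0,\infty)$ with bounded derivative, such that $g(0)=0$ and $0<g\le1$ for $r>0$. We set
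$$q=\dot g/g,\qquad W=1-g^2 .$$

\begin{Lemma}\label{LemEnergy}
For a profile $g$, a number $\delta$ and $u\in H^1(\Hn;\C^N)$,
\begin{equation}\label{EqEnergy}
\cQ_\lambda[u]-\cQ_{\lambda+\delta}[g\Gamma(\chi)u]=\sum_{l\ge0}\Bigl(D_l[u_l]-2\int g^2(u_l,Lu_l)\di\sigma\Bigr),
\end{equation}
where
$$D_l[F]=\int W|\dot F|^2+\Bigl(W\bigl((\nu+l)^2-w\bigr)+g^2\bigl(\dot q+q^2+\delta s^2-n+1\bigr)\Bigr)|F|^2\di\sigma .$$
If $m$ is smooth on an interval and $Wm|F|^2\to0$ at its ends, then the part of $D_l[F]$ over this interval is at least $\int\Xi|F|^2\di\sigma$, with
\begin{equation}\label{EqXi}
\Xi=g^2\bigl(\dot q+q^2+2qm+\delta s^2-n+1\bigr)+W\bigl((\nu+l)^2-w-\dot m-m^2\bigr).
\end{equation}
\end{Lemma}
\begin{proof}
The matrix $\Gamma(\chi)$ is unitary. So (\ref{EqEnergy}) follows from (\ref{EqL}) and from $\int|\partial_\sigma(gF)|^2=\int g^2|\dot F|^2-g\ddot g|F|^2$. For (\ref{EqXi}), expand $\int W|\dot F-mF|^2\ge0$, integrate by parts and use $\dot W=-2g^2q$.
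\end{proof}

\section{Estimating the first two eigenvalues on geodesic balls}\label{SecBalls}

Consider a ball of radius $R$ with first eigenvalue $\lambda$ and second eigenvalue $\lambda+\delta$. By \cite[Lemma 3.1]{BL} these belong to $l=0$ and $l=1$. We call the positive radial parts $z_0$ and $z_1$. Then $y_l=s^{(n-1)/2}z_l$ is the ground state of
\begin{equation}\label{EqRadial}
-\frac{\mathrm d^2}{\mathrm dr^2}+\frac{(\nu+l)^2-\frac14}{s^2}\qquad\text{on }(0,R),
\end{equation}
with eigenvalue $a$ for $l=0$ and $a+\delta$ for $l=1$. A subscript $R$ denotes the value at $r=R$, and
$$E=\delta s_R^2 .$$

\begin{Lemma}\label{LemBalls}
\
\begin{itemize}
\item[a)] For $n=2$ we have $8.89R^{-2}-\frac13\le\delta\le2a$ and $\lambda\le0.651\delta+0.551$.
\item[b)] For $n=3$ we have $\delta\le\frac43a$, $\ a=\pi^2R^{-2}\le0.957\delta+0.638$ and
\begin{equation}\label{EqE}
E\ge10.32+28/\delta .
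\end{equation}
If $R\ge2$, then also $\delta\ge16.4R^{-3}$.
\item[c)] For $n\ge4$ and $\sinh(R-1)\ge n$ we have $\delta\ge(12nR^5)^{-1}$.
\end{itemize}
\end{Lemma}
\begin{proof}
a) We compare (\ref{EqRadial}) with Bessel's operator, using $r^{-2}-\frac13\le s^{-2}\le r^{-2}$. With $j_0^2=5.7831\ldots$ and $j_1^2=14.6819\ldots$ this gives
$$0\le a-j_0^2R^{-2}\le\tfrac1{12},\qquad-\tfrac14\le a+\delta-j_1^2R^{-2}\le0,$$
and the claims follow.

b) Here $a=\pi^2R^{-2}$. Since $j_{3/2}^2=20.1907\ldots$, the same comparison gives $10.32R^{-2}-\frac23\le\delta\le10.33R^{-2}$. This proves the first two claims.

Let $x=R^2\le4$. Multiplying $\delta x\ge10.32-\frac23x$ by
\begin{equation}\label{EqSeries}
s_R^2/x\ge1+\tfrac x3+\tfrac{2x^2}{45}+\tfrac{x^3}{315}+\tfrac{2x^4}{14175}
\end{equation}
yields $E\ge10.32+x(2.773+0.23x)$. The concave function $(2.773+0.23x)(10.32-\frac23x)$ exceeds $28$ at $x=0$ and $x=4$. Hence (\ref{EqE}) holds for $R\le2$.

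Let $R\ge2$. We have $y_1=\coth r\sin br-b\cos br$ with $b^2=a+\delta$. So $bR=\pi+\vartheta$, where $0<\vartheta<\pi/2$ and $\tan\vartheta=b\tanh R$. Therefore
$$\delta R^3=R\vartheta(2\pi+\vartheta)=\tanh R\,(\pi+\vartheta)(2\pi+\vartheta)\,\vartheta\cot\vartheta .$$
If $\vartheta\ge1.12$, the middle expression exceeds $16.4$. The last one, with $\tanh2$ in place of $\tanh R$, is log-concave in $\vartheta$ and exceeds $16.4$ at both ends of $[0,1.12]$. Thus $\delta\ge16.4R^{-3}$.

For (\ref{EqE}) it now suffices that $s_R^2\ge0.63R^3+0.1042R^6$. This follows from (\ref{EqSeries}), because $R^2+\frac13R^4-0.63R^3\ge0.234R^4$ and $\frac{0.234}x+\frac x{315}+\frac{2x^2}{14175}>0.062$. To see the last bound, use $x^2\ge14x-49$.

c) Let $\sinh r_0=n$. For $r>r_0$ we have $s\ge n(r-r_0)$, hence $y_1''\le2(r-r_0)^{-2}y_1$. So the Wronskian $(r-r_0)^2y_1'-2(r-r_0)y_1$ is nonpositive, and $y_1/(r-r_0)^2$ decreases. Consequently at least the fraction $R^{-5}$ of $\int y_1^2$ comes from $r\le r_0+1$, where $s\le3n$. Using $y_1$ as a test function for $l=0$, we obtain
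$$\delta\ge(n-1)\frac{\int y_1^2s^{-2}\di r}{\int y_1^2\di r}\ge\frac{n-1}{9n^2R^5}\ge\frac1{12nR^5}.\qedhere$$
\end{proof}

\section{Proof of Theorem \ref{ThmC}}\label{SecC}

For $n=2,3$ the theorem follows from Theorem \ref{ThmA} and Lemma \ref{LemBalls}. So let $n\ge4$, $\lambda=\lambda_k(\Omega)$ and, in this section only, $\delta=4a/n$.

Let $V_k$ be the real span of the first $k$ eigenfunctions, extended by zero. Then $\cQ_\lambda\le0$ on $V_k\otimes\C^N$. Given a profile $g$, Theorem \ref{ThmCOM} below provides a pole and a nonzero $u\in V_k\otimes\C^N$ such that all components of $g\Gamma(\chi)u$ are orthogonal to $V_k$. These components lie in $H_0^1(\Omega)$. By the Rayleigh-Ritz principle,
\begin{equation}\label{EqRitz}
\cQ_{\lambda+\delta}[g\Gamma(\chi)u]\le0\quad\Longrightarrow\quad\lambda_{k+1}(\Omega)\le\lambda+\delta .
\end{equation}
In view of (\ref{EqEnergy}) and $L\le l$, it is enough to achieve $\Xi\ge2lg^2$ for all $l$. We take $m=\nu+l-Y$ with $Y$ independent of $l$, and put $\epsilon=W/g^2$. Then $\Xi/g^2-2l=T+2l(\epsilon Y+q-1)$, where
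$$T=\epsilon\bigl(\dot Y-Y^2+2\nu Y-w\bigr)+\dot q-(1-q)(n-1+q)-2Yq+\tfrac{4a}ns^2 .$$
It remains to find $g$ and $Y$ with $\epsilon Y\ge1-q$ and $T\ge0$. Write $x=c-1$.

\emph{The case $a\le\frac32$.} Take $g=(1+\epsilon_0)^{-1/2}\tanh\frac r2$ and $Y=(\frac12+b)x$, with constants $\epsilon_0,b\ge0$. Then $q=1$, $\epsilon=\epsilon_0+2(1+\epsilon_0)/x$ and
$$T/x=\epsilon\Bigl(\frac{n-1}2+nb-2a-(b^2+a)x\Bigr)-1-2b+\frac{4a}n(x+2).$$
If $a\le\frac38$ we set $b=0$, so that
$$T/x=\Bigl(\epsilon-\frac4n\Bigr)\Bigl(\frac{n-1}2-a(x+2)\Bigr)+1-\frac2n .$$
The second factor vanishes at some $x\ge n/2$. We can therefore choose $\epsilon_0\ge0$ so that the first factor vanishes at the same point. Both factors decrease in $x$, and hence $T>0$.

If $\frac38\le a\le\frac32$ we set $\epsilon_0=0$. Then
$$T=\frac{4a}nx^2-\Bigl(2b^2+2b+1+2a-\frac{8a}n\Bigr)x+n-1+2nb-4a$$
is concave in $(a,b)$. At $(a,b)=(\frac38,\frac12)$ and $(\frac32,1)$ its discriminant in $x$ equals $-\frac{23}{16}-\frac9{2n}+\frac9{n^2}$ and $-8-\frac{24}n+\frac{144}{n^2}$, respectively. Both are negative, so $T\ge0$ on the segment joining these two points.

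\emph{The case $a\ge\frac32$.} Put $\tau=\frac4{n+4}\le\frac12$, $A=\frac n{4a}(4-3\tau^2+4\tau^3)\le\frac{2n}3$ and $t=s^2/A$. Choose
$$g^2=P:=\frac t{1+t},\qquad Y=(2-\tau)t-\tfrac12Px .$$
Then $q=cW$ and $\epsilon Y=2-\tau-\frac12Wx\ge1-q$. Using $Ws^2=AP$, $cx=s^2-x$, $x^2=s^2-2x$ and $n\tau=4-4\tau$, one finds
\begin{align*}
T={}&(W-\tau)^2\Bigl(\frac{n+4\tau}W+3\Bigr)+(1-\tau)(1-2\tau)-A\Bigl(P^2+\frac{W^2}4\Bigr)\\
&+\frac{AP}{1+c}\Bigl(\frac n2-1+(2-\tau)(2+t)+W-\frac P2\Bigr).
\end{align*}
The last bracket is at least $\frac n2+\frac32+t$, while $1+c\le2+\sqrt{At}\le2+t+\frac n6$. So the last term is at least $AP$, and
$$T\ge\frac{n(W-\tau)^2}W-\frac A4W(5W-4).$$
This is nonnegative if $W\le\frac45$. For $W>\frac45$ it is at least $n\bigl((W-\frac12)^2-\frac16(5W-4)\bigr)$, and this quadratic has no real zero. \qed

\section{Proof of Theorems \ref{ThmA} and \ref{ThmB}}\label{SecAB}

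From now on $R,\lambda,\delta,E,z_0,z_1$ refer to the ball $S_k$. Under the hypotheses of either theorem we have $\delta\le3a$. For $n=2,3$ this is in Lemma \ref{LemBalls}, and for $n\ge4$ it follows from Theorem \ref{ThmC} applied to the ball.

Both $z_0$ and $z_1$ have a simple zero at $R$. We set $g=z_1/z_0$ on $[0,R]$, normalized by $g(R)=1$, and $g=1$ for $r\ge R$. On $(0,R)$ let $\psi=s^\nu z_0$ and $Y=\nu-\dot\psi/\psi$. The radial equations are
\begin{equation}\label{EqPsi}
\ddot\psi=(\nu^2-w)\psi,\qquad\partial_\sigma(\psi^2\dot g)=(n-1-\delta s^2)\psi^2g,
\end{equation}
or, in Riccati form,
\begin{equation}\label{EqRic}
\dot Y=Y^2-2\nu Y+w,\qquad\dot q=(1-q)(n-1+q)+2Yq-\delta s^2 .
\end{equation}
Integrating the second equation in (\ref{EqPsi}) shows that $E>n-1$ and that $q\sim\frac13(E-n+1)(\sigma_R-\sigma)$ as $r\to R$. Also $q\to1$ as $r\to0$. In Section \ref{SecMono} we prove
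\begin{equation}\label{EqKey}
4Yq\ge(1+\beta)\delta s^2\quad\text{on }(0,R),\qquad\text{where }\beta=\frac{E-4(n-1)}{3E}>-1,
\end{equation}
together with $Y>0$. In particular $g$ is a profile.

For a number $\phi$, let $\omega=\max_{i=0,1,2,\dots}i(\phi-n-i)$. Note that $\omega\le\frac14(\phi-n)^2$, and that $\omega=0$ if $\phi\le n+1$. The following lemma is proved in Section \ref{SecPhi}.

\begin{Lemma}\label{LemPhi}
Under the hypotheses of Theorem \ref{ThmA} or Theorem \ref{ThmB}, there are a number $\phi\ge n-1$ and a smooth function $\kappa$ on $[R,\infty)$ with $\kappa(R)=\frac{n-1}2\coth R$, such that
\begin{align}
\beta\delta s^2+2\nu(1-q)^2&\ge(\phi-1)(1-q)_+^2&&(r<R),\label{EqIn}\\
\kappa'-\kappa^2+\frac{\phi\delta}2-a&\ge\frac1{s^2}\Bigl(\frac{(n+1)\phi}2+\omega-\frac{n^2-1}4\Bigr)&&(r\ge R).\label{EqOut}
\end{align}
\end{Lemma}
Letting $r\to R$ in (\ref{EqIn}) gives
\begin{equation}\label{EqWall}
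3\phi\le E-n+1 .
\end{equation}

Choose the pole and $u\in V_k\otimes\C^N$ by Theorem \ref{ThmCOM}. Let $\xi\in\C^N$ be a unit vector such that the mean of $u$ over the sphere $r=R$ is a real multiple of $\xi$. Write $u=f\xi+h$ with $f=\operatorname{Re}\langle\xi,u\rangle$. Since $V_k$ consists of real functions, $h\in V_k\otimes\C^N$. Moreover $h_0(\sigma_R)=0$. We claim that
\begin{equation}\label{EqClaim}
\cQ_{\lambda+\delta}[g\Gamma(\chi)u]\le\cQ_\lambda[u]+\frac2\phi\,\cQ_\lambda[h].
\end{equation}
The right hand side is nonpositive, so both theorems then follow from (\ref{EqRitz}).

By (\ref{EqEnergy}), the claim holds if for each $l$
\begin{equation}\label{EqChannel}
D_l[f_l]+D_l[h_l]+\frac2\phi Q_l[h_l]\ge2\int g^2(u_l,Lu_l)\di\sigma .
\end{equation}
Superscripts ``in'' and ``out'' will denote the parts of an integral over $r<R$ and $r>R$. Thus $D_l^{\rm out}[F]=\int_{r>R}(\delta s^2-n+1)|F|^2\di\sigma$.

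\begin{Fact}\label{FactBoundary}
We have $Q_1^{\rm in}[F]\ge-\frac n2c_R|F(\sigma_R)|^2$ and
$$Q_1^{\rm out}[F]+\int_{r>R}\Bigl(\frac\phi2(\delta s^2-n-1)-\omega\Bigr)|F|^2\di\sigma\ge\frac n2c_R|F(\sigma_R)|^2 .$$
\end{Fact}
\begin{proof}
The function $\zeta=-s^\nu z_0'$ is positive on $(0,R]$ and solves $\ddot\zeta=((\nu+1)^2-w)\zeta$. At $r=R$ we have $\dot\zeta/\zeta=-\frac n2c_R$. Expanding $\int_{r<R}|\dot F-F\dot\zeta/\zeta|^2\ge0$ gives the first bound.

For the second, expand $\int_{r>R}|\dot F+pF|^2\ge0$ with $p=\frac c2+s\kappa$. Here $p(R)=\frac n2c_R$ and $\dot p-p^2=\frac14(s^2-1)+s^2(\kappa'-\kappa^2)$. Now apply (\ref{EqOut}).
\end{proof}

For $l\ge1$ put $M_l=\Lambda_l-\Lambda_1=(l-1)(l+n-1)$, so that $Q_l[F]=Q_1[F]+M_l\int|F|^2$. Define $t_l>0$ and $t_l^*$ by
$$t_l^*=\Lambda_l/t_l-2\nu,\qquad t_l^*-t_l=M_l/\phi .$$
The function $t\mapsto\Lambda_l/t-2\nu-t$ decreases from $M_l$ to $0$ on $[1,l]$, so $1\le t_l\le l$.

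\begin{Fact}\label{FactInside}
We have $D_0^{\rm in}\ge0$, and $D_l^{\rm in}[F]\ge2t_l\int_{r<R}g^2|F|^2\di\sigma$ for $l\ge1$.
\end{Fact}
\begin{proof}
Take $m=\nu-Y+t/q$ in (\ref{EqXi}). This is allowed because $W$ has a double zero at $R$ and $m$ has at most a simple pole there. By (\ref{EqRic}),
$$\Xi=2tg^2+W\Bigl(\Lambda_l-t+\frac t{q^2}\bigl(n-1-\delta s^2+4(Y-\nu)q-t\bigr)\Bigr).$$
For $l=t=0$ this vanishes. For $l\ge1$ and $t=t_l$, write $A=t_l^*-1$, $B=\phi-1$ and $C=t_l-1$. By (\ref{EqKey}) and (\ref{EqIn}), the coefficient of $W$ is at least
$$t_lq^{-2}\bigl(Aq^2+B(1-q)_+^2-C\bigr).$$
As $A\ge C\ge0$, this is nonnegative if $q\ge1$ or $C=0$. Otherwise we use $Aq^2+B(1-q)^2\ge AB/(A+B)$. We have
$$\phi(t_l^*-t_l)=M_l=t_l(t_l^*+2\nu)-2\nu-1\ge t_lt_l^*-1,$$
which reads $AB\ge(A+B+2)C$. Hence $AB/(A+B)\ge C$.
\end{proof}

We now prove (\ref{EqChannel}). For $l=0$ its right hand side vanishes, and $D_0[f_0]$ and $D_0^{\rm in}[h_0]$ are nonnegative. Also $Q_0^{\rm in}[h_0]\ge0$, because $h_0(\sigma_R)=0$ and $\lambda$ is the lowest eigenvalue of the ball. Finally, $D_0^{\rm out}+\frac2\phi Q_0^{\rm out}\ge0$ by Fact \ref{FactBoundary}, since $Q_0[F]=Q_1[F]-(n-1)\int|F|^2$ and $\phi\ge n-1$.

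For $l\ge1$ we apply Lemma \ref{LemSpin} on each sphere, with $t=t_l$ for $r<R$ and $t=\min(l,\phi)$ for $r>R$. By Fact \ref{FactInside} and (\ref{EqWall}), the resulting terms in $f_l$ are bounded by $D_l[f_l]$.

Consider the terms in $h_l$. For $r<R$ we have $2t_lg^2+\frac2\phi M_l\ge2t_l^*g^2$. For $r>R$ we have
$$\Lambda_l/t-2\nu-M_l/\phi\le1+\omega/\phi .$$
Indeed, the left hand side equals $1+(l-1)(\phi-n-l+1)/\phi$ if $l\le\phi$, and $(n-1)/\phi-2\nu$ otherwise. So the terms in $h_l$ leave a surplus of at least
$$\frac2\phi\Bigl(Q_1[h_l]+\int_{r>R}\Bigl(\frac\phi2(\delta s^2-n-1)-\omega\Bigr)|h_l|^2\di\sigma\Bigr),$$
which is nonnegative by Fact \ref{FactBoundary}. This proves (\ref{EqClaim}). \qed

\section{`Center of mass' result for $k$ eigenfunctions}\label{SecCOM}

\begin{Theorem}\label{ThmCOM}
Let $g$ be a profile and let $V\ne\{0\}$ be a finite-dimensional space of real functions in $L^2(\Omega)$. Then there are polar coordinates $(r,\chi)$ about some point of $\Hn$ and a nonzero $u\in V\otimes\C^N$ such that $g(r)\Gamma(\chi)u$ is orthogonal to $V\otimes\C^N$.
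\end{Theorem}

We use the following fact \cite{ABS}. For odd $n'\ge3$, the $+1$ eigenspaces of $\Gamma(y)$, $y\in\mathbb S^{n'-1}$, form a complex vector bundle whose reduced class generates $\tilde K(\mathbb S^{n'-1})\cong\mathbb Z$. In particular, no direct sum of one or more copies of this bundle is trivial.

\begin{proof}
Realize $\Hn$ as the Poincar\'e ball $\mathbb B$. For $p\in\mathbb B$ the isometry
$$T_px=\frac{(1-|p|^2)(x-p)-|x-p|^2p}{1-2x\cdot p+|x|^2|p|^2}$$
maps $p$ to $0$. Let $(r_p,\chi_p)$ be the polar coordinates of $T_px$. Let $X(p)$ be the compression to $V\otimes\C^N$ of multiplication by $-g(r_p)\Gamma(\chi_p)/g(\infty)$. We must show that the Hermitian matrix $X(p)$ is singular for some $p\in\mathbb B$.

The formula for $T_px$ is continuous for $(p,x)\in\overline{\mathbb B}\times\overline\Omega$, and it gives $-p$ when $|p|=1$. So $X$ extends continuously to $\overline{\mathbb B}$, with $X(p)=1\otimes\Gamma(p)$ on the boundary. Suppose that $X$ is invertible everywhere.

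If $n$ is odd, the positive spectral subspaces of $X$ form a bundle over $\overline{\mathbb B}$, which must be trivial. On the boundary it is the sum of $\dim V$ copies of the bundle above, a contradiction.

If $n$ is even, consider for $0\le\tau\le1$ and $(p,t)\in Z=\overline{\mathbb B}\times[-1,1]$ the matrices
$$X_\tau(p,t)=(1-\tau)X(p)+\tau\,1\otimes\Gamma(p)+t\,1\otimes\Gamma_{n+1}.$$
The last term anticommutes with the others, so $X_\tau(p,t)^2=X_\tau(p,0)^2+t^2$. Hence $X_0$ is invertible on $Z$, and every $X_\tau$ is invertible on $\partial Z\cong\mathbb S^n$. The positive bundle of $X_1=1\otimes\Gamma(p,t)$ over $\partial Z$ is then trivial, which is again a contradiction.
\end{proof}

\section{A monotonicity lemma}\label{SecMono}

\begin{Lemma}\label{LemMono}
If $\delta\le3a$, then $Y>0$ and (\ref{EqKey}) holds. Moreover, with $\gamma=(1-\beta)/2$,
\begin{equation}\label{EqForward}
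\delta s^2\ge\Bigl(\frac{n+1}\gamma+\frac1{\gamma^2\delta}\Bigr)(1-q)_+^2\qquad\text{on }(0,R].
\end{equation}
\end{Lemma}

Near $r=0$ we have $Y\sim w/n$, and $\dot Y>0$ wherever $Y=0$. So $Y>0$ on $(0,R)$. The proof rests on two properties of $U=w/Y$, which satisfies
\begin{equation}\label{EqU}
\dot U=U(2c+2\nu-U)-w,
\end{equation}
with $U=n$ at $r=0$ and $U\sim w_R(\sigma_R-\sigma)$ as $r\to R$.

\begin{Fact}\label{FactEta}
The function $\eta=2c+2\nu-U$ is positive and increasing.
\end{Fact}
\begin{proof}
We first show that $\dot U\le0$ wherever $U<n$. Let $y=U(r_1)<n$. The function $c\mapsto y(2c+2\nu-y)-(a+\frac14)(c^2-1)$ is concave and positive at $c=1$. By (\ref{EqU}) it is nonpositive at the first point where $U=y$. Hence it is nonpositive at $r_1$.

Next, $\eta=0$ at $r=0$ and $\dot\eta=(a+\frac94)s^2-\eta U$. So $\eta\sim(a+\frac94)r^2/(n+2)$, and $\dot\eta>0$ for small $r$. At a first zero of $\dot\eta$ we would have $\dot U=2s^2>0$, hence $U\ge n$ and $\eta\le2c-2$. But then $\ddot\eta=2s^2\bigl((a+\frac94)c-\eta\bigr)>0$, which is impossible at a first zero.
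\end{proof}

\begin{Fact}\label{FactJ}
The function $J=U/(w_R-w)$ is nondecreasing.
\end{Fact}
\begin{proof}
Its boundary values are $J(0)=n/w_R$ and $J(R)=1/(2c_R)$. By (\ref{EqU}) we have $(w_R-w)\dot J=F(w,J)$, where
$$F(w,y)=2cw_Ry+2\nu y(w_R-w)-y^2(w_R-w)^2-w .$$
Since $c$ is a concave function of $w$, so is $F(\cdot,y)$ for $y>0$.

Suppose $\dot J(r_1)<0$, and let $y=J(r_1)$. If $J(0)\ge y$, then $F(0,y)=w_Ry(n-w_Ry)\ge0$. If $J(0)<y$, then $F(\cdot,y)\ge0$ at the first point where $J=y$. Likewise, if $J(R)\le y$, then $F(w_R,y)=w_R(2c_Ry-1)\ge0$, and otherwise $F(\cdot,y)\ge0$ at the last point where $J=y$. So $F(\cdot,y)$ is nonnegative somewhere on each side of $r_1$ and negative at $r_1$. This contradicts concavity.
\end{proof}

\begin{proof}[Proof of Lemma \ref{LemMono}]
Define $\epsilon\in(0,1)$ by $3\epsilon(a+\frac14)=\delta-(n-1)s_R^{-2}$. Then (\ref{EqKey}) says that $q\ge\tilde q:=\epsilon U$. Let
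$$\Phi=(1-\tilde q)(n-1+\tilde q)+2Y\tilde q-\delta s^2-\dot{\tilde q}.$$
From (\ref{EqU}) we obtain
$$\frac\Phi U=\frac{n-1}{w_RJ}-\epsilon\bigl(2c+4\nu-(1-\epsilon)U\bigr),$$
which is decreasing by Facts \ref{FactEta} and \ref{FactJ}. Choose $\tilde g>0$ with $\dot{\tilde g}=\tilde q\tilde g$. By (\ref{EqRic}), the function $I=\psi^2g\tilde g\,(q-\tilde q)$ satisfies $\dot I=\psi^2g\tilde g\,\Phi$. It tends to zero at both ends of $(0,R)$, and its derivative can change sign only from positive to negative. Thus $I\ge0$, which is (\ref{EqKey}).

Now let $t=1-q\le1$. By (\ref{EqRic}) and (\ref{EqKey}), $\dot t\le\gamma\delta s^2-(n-1)t$ wherever $t\ge0$. Define $y\ge0$ by $s^2=(n+1)y+y^2$. Then $c\ge1+y$, and therefore
$$\dot y=\frac{2cy(n+1+y)}{n+1+2y}\ge y(2+y)=s^2-(n-1)y .$$
So $t-\gamma\delta y$ decreases wherever it is positive. As it vanishes at $r=0$, we conclude that $t\le\gamma\delta y$. Inserting this into $\delta s^2=\delta(n+1)y+\delta y^2$ and using $t_+\ge t_+^2$ gives (\ref{EqForward}).
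\end{proof}

\section{Choice of the parameter $\phi$}\label{SecPhi}

Here we prove Lemma \ref{LemPhi}. Put
$$\varrho=\frac\beta\gamma=\frac{E-4(n-1)}{E+2(n-1)},\qquad\phi_*=n-1+(n+1)\varrho+\frac{\varrho(2+\varrho)}\delta .$$
Since $1/\gamma=2+\varrho$, inequality (\ref{EqForward}) shows that (\ref{EqIn}), and with it (\ref{EqWall}), holds whenever $\varrho\ge0$ and $\phi\le\phi_*$.

The bracket in (\ref{EqOut}) is positive for $\phi\ge n-1$. So for constant $\kappa$ it suffices to check (\ref{EqOut}) at $r=R$, where it reads
\begin{equation}\label{EqOut2}
\frac\phi2(E-n-1)-\omega+\frac{n-1}2\ge\lambda s_R^2=\frac\lambda\delta E .
\end{equation}
We use Lemma \ref{LemBalls} throughout.

\begin{proof}[Proof of Lemma \ref{LemPhi} for $n=2$]
Suppose $E\ge14$. Then $\varrho\ge\frac58$, and we take $\phi=\phi_*\ge2.875+1.64/\delta$. By (\ref{EqWall}), $\omega\le\frac14\phi(\phi-2)\le\frac1{12}\phi(E-7)$. So the left hand side of (\ref{EqOut2}), divided by $E$, is at least
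$$\frac\phi2\Bigl(\frac56-\frac{11}{6E}\Bigr)\ge0.35\phi\ge1+\frac{0.57}\delta\ge\frac\lambda\delta .$$

Suppose $E<14$. At $r=R$, inequality (\ref{EqForward}) reads $s_R^2\le\gamma E(\gamma E-3)$, where $\gamma E=(E+2)/3$. Hence $R<2$, and (\ref{EqSeries}) gives $E\ge8.89+2.63R^2$. It follows that $R^2<2$, $\delta>4$ and $\varrho>0.449$. Take $\phi=2.34\le\phi_*$, so that $\omega=0$. Then (\ref{EqOut2}) holds because $1.17-3.01/E>0.83$, while $\lambda/\delta<0.79$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{LemPhi} for $n=3$]
We have
$$E\ge10.32,\qquad s_R^2\le\frac{E(E-10.32)}{28},\qquad as_R^2\le0.957E+0.638s_R^2 .$$
For $E\le20$ we take $\phi=2+4\varrho=6(E-4)/(E+4)\in[2.64,4]$, so that $\omega=0$. We shall use the convex function
$$G(E)=\frac\phi2(E-4)-0.957E=\frac{3(E-4)^2}{E+4}-0.957E .$$

\emph{The case $E\le12$.} Let $t=s_R/s\in(0,1]$ and $\kappa=\bigl(c_R+0.85(1-t)\bigr)/s_R$. Since $2(c_R-1)\le s_R^2$,
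$$s_R^2(\kappa'-\kappa^2)\ge0.85t^2-(1.85-0.85t)^2-1.85s_R^2 .$$
Thus (\ref{EqOut}) follows from
$$\tfrac12\phi E-(a+1.85)s_R^2\ge(2\phi-2.85)t^2+(1.85-0.85t)^2 .$$
The right hand side is convex in $t$, and on $[0,1]$ it is largest at $t=1$. So it suffices that $G(E)+1.85\ge2.488s_R^2$. The tangent at $10.32$ gives $G(E)\ge-1.51+1.1(E-10.32)$, while $2.488s_R^2\le1.07(E-10.32)$.

\emph{The case $12\le E\le20$.} The tangent at $12$ gives $G(E)\ge0.516+1.293(E-12)$. So (\ref{EqOut2}) follows from
$$1.516+1.293(E-12)\ge1.638\,E(E-10.32)/28 .$$
This holds at $E=12$ and $E=20$, and hence in between by convexity.

\emph{The case $E\ge20$.} Put $\mu=1/\delta$ and $v=1-\varrho=12/(E+4)\le\frac12$. Take
$$\phi=\phi_*=6-4v+(1-v)(3-v)\mu .$$
By (\ref{EqE}), $\phi-5\le1+3\mu\le\frac3{28}E$. Therefore $\omega-1\le\frac14(\phi-1)(\phi-5)\le\frac3{112}\phi E$, and (\ref{EqOut2}) follows from $\frac\phi2\bigl(\frac{53}{56}-\frac4E\bigr)\ge(1+a)\mu$. Since $4/E=v/(3-v)\le0.4v$, it is enough to show
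\begin{equation}\label{EqLast}
(2.839-1.947v)\Bigl(1-0.4v+\frac{1-v}2\mu\Bigr)\ge(1+a)\mu .
\end{equation}

If $R\ge3.6$, then $E\ge16.4s_R^2R^{-3}>117$ and $v<0.1$. The left hand side of (\ref{EqLast}) is then at least $2.5+1.18\mu$. This suffices, because
$$R^2(2.5\delta+0.18)\ge41/R+0.18R^2>12>\pi^2=R^2a .$$

If $R\le3.6$, then $\mu\le2.85$. We have $(1+a)\mu\le0.957+1.638\mu$, and (\ref{EqE}) gives $\mu v\le0.429-0.511v$. So (\ref{EqLast}) follows from
$$1.882-3.083v+0.778v^2\ge0.219\mu+(0.429-0.511v)(2.393-0.973v),$$
and this in turn follows from $0.219\mu+1.443v\le0.855$. For $\mu\le0.6$ the last inequality holds because $v\le\frac12$. For $0.6\le\mu\le2.85$ we use $v\le0.429/(\mu+0.511)$. The resulting convex function of $\mu$ is below $0.81$ at both ends.
\end{proof}

\begin{proof}[Proof of Lemma \ref{LemPhi} for $n\ge4$ and $R\ge C_0\log n$]
A sine test function on $(R/2,R)$ in (\ref{EqRadial}) gives $a\le4\pi^2R^{-2}+\nu^2\sinh^{-2}(R/2)$. So $a\le\frac1{200}$ if $C_0$ is large. By Lemma \ref{LemBalls} and Theorem \ref{ThmC},
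$$(12nR^5)^{-1}\le\delta\le4a/n .$$
Take $\phi=4\lambda/\delta$, so that $n-1\le\phi\le48n^3R^5$. Since $n\le\exp(R/C_0)$ and $R\ge C_0$, a sufficiently large absolute constant $C_0$ ensures
$$\beta\ge\tfrac14,\qquad\tfrac14\delta\sinh^2(R-30)\ge\phi,\qquad\lambda s_R^2\ge\tfrac12(n+1)\phi+\tfrac14\phi^2 .$$
These give (\ref{EqOut2}), and also (\ref{EqIn}) for $r\ge R-30$. It remains to show that $q\ge1$ for $r\le R-30$.

On the initial interval where $(2c+2\nu)\delta\le\frac12$, Fact \ref{FactEta} gives $2Y=2w/U\ge\delta s^2$. By (\ref{EqRic}),
$$\partial_\sigma(1-q)\le-(n-1+q-2Y)(1-q)$$
there. At $r=0$ the first factor equals $n>0$ and $1-q$ vanishes. So $q\ge1$ near $r=0$, and by Gronwall's lemma on the whole interval.

Beyond this interval we have $\delta s\ge\frac15$. Hence $(n-1)s^{-2}\le\delta/2$ and $\nu^2s^{-2}\le100a^2\le a$, so that $y_0$ is concave on $[r,R]$. As $g$ increases, (\ref{EqPsi}) yields
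$$q(r)=\frac{s}{y_0^2g}\int_r^R\Bigl(\delta-\frac{n-1}{s^2}\Bigr)y_0^2g\di r\ge s\cdot\frac\delta2\cdot\frac{R-r}3\ge\frac{R-r}{30}.$$
This is at least $1$ for $r\le R-30$.
\end{proof}

\end{document}
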